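\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ppb}{{\overline{\mathfrak{p}}}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\MHG}{\mathfrak{M}_H(G)}
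\newcommand{\cyc}{{\rm cyc}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[Generic failure of the $\MHG$-conjecture]
{On the generic failure of the $\MHG$-conjecture in $3$-division towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\bQ$ be an elliptic curve, ordinary at $3$, such that $E[3]$ is induced from a fixed real quadratic field in which $3$ splits. We prove that for all such $E$ outside a set of $j$-invariants of density zero, the dual Selmer group of $E$ over $\bQ(E[3^\infty])$ does not belong to the category $\MHG$ of Coates--Fukaya--Kato--Sujatha--Venjakob. In particular, it has no characteristic element in their sense. The proof uses no numerical computation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

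Let $E/\bQ$ be an elliptic curve, let $p$ be an odd prime of good ordinary or multiplicative reduction, and set
\[
F_\infty=\bQ(E[p^\infty]),\qquad G=\Gal(F_\infty/\bQ),\qquad H=\Gal(F_\infty/\bQ^\cyc),
\]
where $\bQ^\cyc$ is the cyclotomic $\bZ_p$-extension. Write $X(E/F_\infty)$ for the Pontryagin dual of the $p^\infty$-Selmer group of $E$ over $F_\infty$. It is a finitely generated module over $\Lambda(G)=\bZ_p[[G]]$.

The proofs of the $p$-part of the Birch and Swinnerton-Dyer formula in \cite{JSW} and \cite{Cas} descend from a main conjecture by means of a control theorem. For $E/\bQ$ of analytic rank at most one, the full formula has now been announced in \cite{OAI}. For the twists of $E$ by the Artin representations of $G$, the main conjecture from which one hopes to descend is that of Coates--Fukaya--Kato--Sujatha--Venjakob \cite{CFKSV}. Its algebraic side is defined only if $X(E/F_\infty)$ lies in the category $\MHG$ of finitely generated $\Lambda(G)$-modules $X$ such that $X/X[p^\infty]$ is finitely generated over $\Lambda(H)$. The $\MHG$-conjecture asserts that it always does. We show that for $p=3$ there are natural families in which it almost never does.

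Let $M$ be a real quadratic field in which $3$ splits. Let $\cE_M$ be the set of elliptic curves $E/\bQ$, with good ordinary or multiplicative reduction at $3$, such that
\[
E[3]\simeq{\rm Ind}_{G_M}^{G_\bQ}\psi\quad\textrm{for some character $\psi:G_M\rightarrow\bF_3^\times$.}
\]
Let $\cJ_M$ be the set of $j$-invariants of the curves in $\cE_M$ having good reduction at $3$. For $\cJ\subseteq\bQ$, write $\cJ(B)$ for the set of elements of $\cJ$ of height at most $B$.

\begin{ThmA}
Let $p=3$, let $M$ be a real quadratic field in which $3$ splits, and assume that $3$ is a norm from $M$. Then there is a set $\cZ_M\subseteq\bQ$ with
\[
\#\cZ_M(B)=o(B^{1/6}),\qquad\textrm{whereas}\qquad\#\cJ_M(B)\gg B^{1/6},
\]
such that every $E\in\cE_M$ with $j(E)\notin\cZ_M$ satisfies
\[
X(E/F_\infty)\notin\MHG.
\]
For these curves $X^-/3X^-$ is nevertheless a torsion $\bF_3[[G_1]]$-module, where
\begin{itemize}
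\item $G_1=\Gal(F_\infty/\bQ(E[3]))$; and
\item $X^-$ is the summand of $X(E/F_\infty)$ on which $-1\in G$ acts as $-1$.
\end{itemize}
Thus the $\MHG$-conjecture fails for $100\%$ of the $j$-invariants in $\cJ_M$.
\end{ThmA}

\begin{rem}
The norm hypothesis is needed for $\cE_M$ to be nonempty (Lemma~\ref{lem:hesse}). It holds, for instance, for $M=\bQ(\sqrt{13})$. For $E\in\cE_M$ the group $G$ has no element of order $3$, so the algebraic theory of \cite[\S\S2--3]{CFKSV} applies to it. Membership in $\MHG$ is unchanged on passing to an open subgroup, so the conjecture also fails for the pro-$3$ extension $F_\infty/\bQ(E[3])$.
\end{rem}

The conjecture was stated for good ordinary $p\geqslant 5$ in \cite[Conj.~5.1]{CFKSV}. For its extension to odd $p$, to other $p$-adic Lie extensions and to multiplicative reduction, see \cite{CS} and \cite{Lim}. It is known to imply that cyclotomic $\mu$-invariants match the $\mu$-invariant of the whole tower (\cite[\S5]{CFKSV}, \cite{Lim}), and this is the point at which it breaks down here. Kleine--Matar--Sujatha \cite{KMS} have given examples where the analogous property fails for signed Selmer groups at supersingular primes.

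We stress two limits of Theorem~A. It concerns $p=3$ only, and we prove nothing for $p\geqslant 5$. Also, we do not know whether $\cZ_M$ can be taken to be empty.

\medskip
Write $3=\pp\ppb$ in $M$. Over $M$, the module $E[3]$ is a sum of two lines, of which one lies in the formal group at $\pp$ and the other at $\ppb$. As a result, $X^-/3X^-$ is governed by cubic extensions which are split above one of these two primes and unrestricted above the other. The proof then has three steps.

\begin{enumerate}
\item \emph{Reduction to a lifting problem} (\S\ref{sec:Selmer}). Over the cyclotomic tower, the real field $M$ has too many units for this local condition. They give a nonzero Selmer class $x$ with coefficients in $\bF_3((T))$, and hence a positive $\mu$-invariant. We show that the conjecture fails as soon as $x$ does not lift along some Kummer class $b\in M^\times$ with $b^{1/3}\in F_\infty$.

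\item \emph{A formula for the obstruction} (\S\ref{sec:reciprocity}). The obstruction to lifting defines a homomorphism $\Phi:M^\times\rightarrow\bF_3((T))$. Global reciprocity expresses $\Phi(b)$, up to a bounded error, as a sum over the primes dividing $b$. A prime which splits completely in exactly $n$ layers of the cyclotomic tower contributes a term with denominator $T^{3^n}$.

\item \emph{Variation of $E$} (\S\S\ref{sec:level}--\ref{sec:proof}). The curves in $\cE_M$ are parametrized by elements $\gamma\in M$ of norm $3$, and one may take $b=\gamma/\overline\gamma$. The exceptional curves therefore lie in one level set of a homomorphism. The poles found in (2) force this set to have density zero.
\end{enumerate}

Several ingredients have well-known sources. Forcing $\mu>0$ by a submodule of $E[p]$ is the method of \cite[\S5]{Gr}, and Drinen \cite{Dr} showed that over number fields such a $\mu$-invariant cannot always be removed by an isogeny. The divisibility argument in Theorem~\ref{thm:criterion} is modelled on Greenberg's, and takes the place of the theorem of Ochi--Venjakob \cite{OV} on pseudo-null submodules. The use of Massey products to study Iwasawa modules over Kummer extensions is due to Sharifi \cite{Sh}. The matching of primes of comparable size in Theorem~\ref{thm:density} is borrowed from Bergelson--Richter \cite{BR}.

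\section{Selmer groups}\label{sec:Selmer}

From now on $p=3$, and $M$ is a real quadratic field in which $3=\pp\ppb$ splits. A bar denotes conjugation in $M$, the letter $\qq$ stands for either of $\pp$ and $\ppb$, and $K=M(\mu_3)$. Let $\omega$ be the mod $3$ cyclotomic character. We identify $\mu_3^{\otimes 2}$ with $\bF_3$.

The letter $\Sigma$ denotes a finite set of places of $M$ containing those above $3$ and $\infty$, and $M_\Sigma$ is the maximal extension of $M$ unramified outside $\Sigma$. For $M\subseteq L\subseteq M_\Sigma$ we put $G_\Sigma(L)=\Gal(M_\Sigma/L)$, and we abbreviate $G_\Sigma=G_\Sigma(M)$.

\subsection{Definitions}

Let $E\in\cE_M$. Then $E[3]=W_1\oplus W_2$, where the lines $W_i$ are stable under $G_M$ and are exchanged by every other element of $G_\bQ$. Their characters take values in $\{\pm1\}$ and have product $\omega$. Hence they differ on each inertia group above $3$, and $W_1,W_2$ are the only lines stable under such a group.

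For a place $w\mid 3$ of $\overline\bQ$, let $C_w\simeq\bQ_3/\bZ_3$ be the subgroup of $E[3^\infty]$ coming from the formal group at $w$. Inertia at $w$ acts trivially on $E[3^\infty]/C_w$, and $C_{\sigma w}=\sigma C_w$ for $\sigma\in G_\bQ$. We may therefore number the lines so that
\begin{equation}\label{eq:lines}
C_w[3]=W_1\quad\textrm{for all $w\mid\pp$},\qquad C_w[3]=W_2\quad\textrm{for all $w\mid\ppb$}.
\end{equation}
Inertia above $\pp$ acts on $E[3]$ by ${\rm diag}(\omega,1)$, and inertia above $\ppb$ by ${\rm diag}(1,\omega)$. So $\Gal(\bQ(E[3])/\bQ)$ is dihedral of order $8$, and $K$ is the fixed field of its center $\{\pm1\}$. The group $G_1\subseteq 1+3{\rm M}_2(\bZ_3)$ is pro-$3$ and torsion-free. If $g\in G$ reduces to $-1$, then $g^{3^n}\rightarrow-1$. Hence $-1\in G$, and
\[
\Gal(F_\infty/K)=\{\pm1\}\times G_1.
\]

Let $E'/K$ be the quadratic twist of $E$ by the projection to $\{\pm1\}$. Put $A=E'[3^\infty]$ and $K_\infty=K(A)$. Then $K_\infty$ is the subfield of $F_\infty$ fixed by $-1$, so it is Galois over $\bQ$. We identify $\Gal(K_\infty/K)$ with $G_1$, and set $H_1=G_1\cap H=\Gal(K_\infty/K^\cyc)$. Since $[F_\infty:K_\infty]=2$, the module $X^-$ is the dual of the $3^\infty$-Selmer group $\Sel(E'/K_\infty)$.

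Let $S$ consist of the places of $M$ above $3$, $\infty$, and the primes $\ell$ with $\ord_\ell(j(E))<0$. As $E'[3]\subseteq E'(K)$, the curve $E'$ is semistable away from $3$. So it has good reduction outside $S$, and multiplicative reduction at the finite places $w\nmid 3$ above $S$. At the latter places the decomposition group in $G_1$ has dimension two. The absolute Galois group of $K_{\infty,w}$ then has order prime to $3$, and the local condition at $w$ is empty.

At $w\mid 3$ the field $K_{\infty,w}$ is deeply ramified. By Coates--Greenberg \cite[Prop.~4.3]{CG}, the image of the Kummer map is then the image of $H^1(K_{\infty,w},C_w)$. Thus
\begin{equation}\label{eq:Sel}
\Sel(E'/K_\infty)=\ker\Bigl\{H^1(G_S(K_\infty),A)\longrightarrow\cH(A/C):=\varinjlim_L\bigoplus_{w\mid 3}H^1(L_w,A/C_w)\Bigr\},
\end{equation}
where $L$ runs over the finite extensions of $K$ in $K_\infty$.

\begin{defn}
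For $K^\cyc\subseteq\mathcal{L}\subseteq K_\infty$, put $\cH_\qq(\mathcal{L})=\varinjlim_{L\subseteq\mathcal{L}}\bigoplus_{w\mid\qq}H^1(L_w,\bF_3)$. The \emph{residual Selmer group} split at $\qq$ is
\[
Y_\qq(\mathcal{L}):=\ker\bigl\{H^1(G_S(\mathcal{L}),\bF_3)\longrightarrow\cH_\qq(\mathcal{L})\bigr\}.
\]
We write $Z$, $Z_\qq$ and $N_\qq$ for the Pontryagin duals of $H^1(G_S(K_\infty),\bF_3)$, $\cH_\qq(K_\infty)$ and $Y_\qq(K_\infty)$.
\end{defn}

Letting $R_\qq$ be the kernel of $Z_\qq\rightarrow Z$, we have an exact sequence
\begin{equation}\label{eq:four}
0\longrightarrow R_\qq\longrightarrow Z_\qq\longrightarrow Z\longrightarrow N_\qq\longrightarrow 0.
\end{equation}
The Galois action on $A$ is trivial over $K_\infty$, so the cohomology groups in \eqref{eq:Sel} are groups of homomorphisms. By \eqref{eq:lines}, the map induced by \eqref{eq:Sel} on $3$-torsion subgroups is the direct sum of the two maps $H^1(G_S(K_\infty),\bF_3)\rightarrow\cH_\qq(K_\infty)$. In particular,
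\begin{equation}\label{eq:mod3}
X^-/3X^-\simeq N_\pp\oplus N_\ppb.
\end{equation}

\subsection{Selmer groups over the cyclotomic tower}

Let $\Gamma=\Gal(\bQ^\cyc/\bQ)$. Identify $\Omega=\bF_3[[\Gamma]]$ with $\bF_3[[T]]$ by sending a topological generator to $1+T$, and let $\cK=\bF_3((T))$. Let $\Psi:G_\bQ\rightarrow\Gamma\subseteq\Omega^\times$ be the tautological character. Let $\iota$ be the involution of $\cK$ which inverts $\Gamma$; it exchanges $\Psi$ and $\Psi^{-1}$.

For a finite $\bF_3[G_\Sigma]$-module $U$, put $U_\Psi=U\otimes\cK(\Psi)$ and
\[
\Sel_\qq(U):=\ker\bigl\{H^1(G_\Sigma,U_\Psi)\longrightarrow H^1(M_\qq,U_\Psi)\bigr\}.
\]
Cohomology is continuous. The Euler characteristic formulas and the local and global duality theorems \cite[Ch.~VII--VIII]{NSW} hold for these coefficients: pass to the limit over $\Omega/T^n$ and invert $T$.

Since $\Psi$ has infinite order on the decomposition group of every finite place, $H^0$ of $U_\Psi$ vanishes both globally and at each finite place. It follows that an exact sequence $0\rightarrow U'\rightarrow U\rightarrow U''\rightarrow 0$ gives an exact sequence
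\begin{equation}\label{eq:leftexact}
0\longrightarrow\Sel_\qq(U')\longrightarrow\Sel_\qq(U)\longrightarrow\Sel_\qq(U'').
\end{equation}

Let $L\subseteq M_\Sigma$ be a finite Galois extension of $M$ with $L\cap M^\cyc=M$, and take $U=\bF_3[\Gal(L/M)]$. Shapiro's lemma identifies $H^i(G_\Sigma(L^\cyc),\bF_3)$ with $H^i(G_\Sigma,U\otimes(\cK/\Omega)(\Psi))$. This is a cofinitely generated $\Omega$-module of corank $\dim_\cK H^i(G_\Sigma,U_\Psi)$. The same holds above $\qq$, compatibly with localization. In particular, if $\Sigma=S$ and $K\subseteq L\subseteq K_\infty$, then
\begin{equation}\label{eq:corank}
{\rm corank}_\Omega\,Y_\qq(L^\cyc)=\dim_\cK\Sel_\qq(\bF_3[\Gal(L/M)]).
\end{equation}

\begin{prop}\label{prop:cyc}
The following hold for every $\Sigma$.
\begin{enumerate}
\item[(a)] $H^2(G_\Sigma(K^\cyc),\bF_3)=0$.
\item[(b)] For $\xi\in\{1,\omega\}$ and $v$ finite, $H^1(M_v,\cK(\xi\Psi^{\pm1}))$ has dimension $1$ if $v\mid 3$ and $0$ otherwise.
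\item[(c)] $H^i(G_\Sigma,\cK(\Psi^{\pm1}))=0$ for $i=1,2$.
\item[(d)] Localization is an isomorphism
\[
H^1(G_\Sigma,\cK(\omega\Psi))\simeq H^1(M_\pp,\cK(\omega\Psi))\oplus H^1(M_\ppb,\cK(\omega\Psi)).
\]
\end{enumerate}
In particular, $\Sel_\qq(\bF_3)=0$, while $\Sel_\qq(\mu_3)$ is one-dimensional and independent of $\Sigma$.
\end{prop}

\begin{proof}
The field $K$ is abelian over $\bQ$, so its classical $\mu$-invariant vanishes by Ferrero--Washington \cite{FW}. The direct limit of the $3$-class groups in $K^\cyc/K$ is therefore divisible \cite{Iw}. The Brauer group of $K^\cyc$ has no $3$-torsion, because all its nonarchimedean local degrees are divisible by $3^\infty$. Part (a) now follows from the Kummer sequence over the ring of $\Sigma$-integers of $K^\cyc$.

In (b), the groups $H^0$ vanish, and so do the groups $H^2$ by duality. The local Euler characteristic formula gives the result.

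By (a), we have $H^2(G_\Sigma,\cK(\xi\Psi^{\pm1}))=0$ for $\xi\in\{1,\omega\}$. Since $M$ has two real places, the global Euler characteristic formula shows that $H^1$ has dimension $0$ for $\xi=1$ and dimension $2$ for $\xi=\omega$. This proves (c). By Poitou--Tate duality and (b), the cokernel of the map in (d) embeds in the dual of $H^1(G_\Sigma,\cK(\Psi^{-1}))=0$. Both sides have dimension $2$, so (d) follows.
\end{proof}

\subsection{Control theorems}

For a finite extension $L$ of $K$ in $K_\infty$, put $P=\Gal(K_\infty/L)$ and $H_L=\Gal(K_\infty/L^\cyc)$. These are torsion-free pro-$3$ Lie groups, so $\Omega(P)=\bF_3[[P]]$ and $\Omega(H_L)=\bF_3[[H_L]]$ are Noetherian domains \cite{AB}. In particular, ranks of modules over them are defined.

Call a finitely generated $\Omega(P)$-module $D$ \emph{small} if it is finitely generated over $\Omega(H_L)$. By Nakayama's lemma, this holds exactly when the module of coinvariants $D_{H_L}$ is finite. Submodules of small modules are small, and $\Omega(P)$ is not small. Hence small modules are torsion.

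\begin{lem}\label{lem:rank}
Let $D$ be a finitely generated $\Omega(P)$-module, and let $r$ be the rank of $D_{H_L}$ over $\Omega(P/H_L)$. Then $D$ has rank at most $r$. If $H_1(H_L,D)$ is finite, then $D$ has rank $r$ and its torsion submodules are small.
\end{lem}

\begin{proof}
Lift $r$ independent elements of $D_{H_L}$ to obtain a map $f:\Omega(P)^r\rightarrow D$. Its cokernel $D''$ has finite coinvariants, so it is small. This proves the first claim.

Suppose that $H_1(H_L,D)$ is finite. The group $H_2(H_L,D'')$ is finite because $D''$ is small. Hence $H_1(H_L,{\rm im}(f))$ is finite. Since $f$ is injective on coinvariants, this group surjects onto $\ker(f)_{H_L}$. So $\ker(f)$ is small, hence torsion, hence zero. Thus $D$ has rank $r$, and each of its torsion submodules injects into $D''$.
\end{proof}

\begin{prop}\label{prop:control}
For $L$ as above, the restriction maps
\[
H^1(G_S(L^\cyc),\bF_3)\rightarrow H^1(G_S(K_\infty),\bF_3)^{H_L},\qquad
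\cH_\qq(L^\cyc)\rightarrow\cH_\qq(K_\infty)^{H_L},
\]
and $Y_\qq(L^\cyc)\rightarrow Y_\qq(K_\infty)^{H_L}$ have finite kernels and cokernels. The modules $Z$ and $Z_\qq$ are finitely generated of rank $2$ over $\Omega(G_1)$, and their torsion submodules are small.
\end{prop}

\begin{proof}
Every closed subgroup of $G_1$ has finite cohomology with coefficients in $\bF_3$. The field $L^\cyc$ has finitely many places above $\qq$, and $\cH_\qq(K_\infty)$ is the sum over them of the modules coinduced to $H_L$ from $H^1(K_{\infty,w},\bF_3)$. So the assertion for the first two maps follows from inflation-restriction. For the third it follows from the snake lemma.

Now take $L=K$, so that $H_L=H_1$. By Proposition~\ref{prop:cyc}, the $H_1$-coinvariants of $Z$ and $Z_\qq$ are finitely generated of rank $2$ over $\Omega$. Nakayama's lemma gives finite generation over $\Omega(G_1)$. In the Hochschild--Serre spectral sequence, the kernel of
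\[
d_2:H^1(H_1,H^1(G_S(K_\infty),\bF_3))\longrightarrow H^3(H_1,\bF_3)
\]
is a subquotient of $H^2(G_S(K^\cyc),\bF_3)=0$. So the first homology group of $H_1$ with coefficients in $Z$ is finite. The same argument applies to $Z_\qq$, using Shapiro's lemma and the vanishing of $H^2(K^\cyc_w,\bF_3)$. We conclude by Lemma~\ref{lem:rank}.
\end{proof}

For $b\in M^\times$, let $U_b$ be the extension of $G_M$-modules
\[
0\longrightarrow\bF_3\longrightarrow U_b\longrightarrow\mu_3\longrightarrow 0
\]
whose class in ${\rm Ext}^1(\mu_3,\bF_3)=H^1(M,\mu_3)$ is the Kummer class of $b$.

\begin{thm}\label{thm:criterion}
Let $E\in\cE_M$. Suppose that some $b\in M^\times$ is a cube in $F_\infty$ and satisfies $\Sel_\pp(U_b)=0$. Then $X^-/3X^-$ is $\Omega(G_1)$-torsion, and $X(E/F_\infty)\notin\MHG$.
\end{thm}

\begin{proof}
Since $\Sel_\pp(\mu_3)\neq0$, the extension $U_b$ is nonsplit. So $L=K(b^{1/3})$ is an $S_3$-extension of $M$. It lies in $K_\infty$, and $L\cap M^\cyc=M$.

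The module $U_b$ is generated by any vector outside $\bF_3$. It is therefore a quotient of $\bF_3[\Gal(L/M)]$, and the kernel has composition factors $\bF_3,\bF_3,\mu_3,\mu_3$. By \eqref{eq:leftexact}, \eqref{eq:corank} and Proposition~\ref{prop:cyc},
\[
{\rm corank}_\Omega\,Y_\pp(L^\cyc)\leqslant 2.
\]
By Proposition~\ref{prop:control} and Lemma~\ref{lem:rank}, the rank of $N_\pp$ over $\Omega(P)$ is then at most $2$, where $P=\Gal(K_\infty/L)$. But $\Omega(G_1)$ is free of rank $3$ over $\Omega(P)$, so it does not embed in $N_\pp$. Hence $N_\pp$ is $\Omega(G_1)$-torsion. Conjugating by an element of $G_\bQ\smallsetminus G_M$ shows that $N_\ppb$ is torsion as well. The first claim now follows from \eqref{eq:mod3}.

Comparing ranks in \eqref{eq:four}, we see that $R_\qq$ is torsion. By Proposition~\ref{prop:control} it is small.

We next bound $X^-[3]$. The module coinduced from $\bF_3$ along $K_\infty/K^\cyc$ is a union of successive extensions of $\bF_3$, since $H_1$ is pro-$3$. So Proposition~\ref{prop:cyc}(a) and Shapiro's lemma give $H^2(G_S(K_\infty),\bF_3)=0$, and $H^1(G_S(K_\infty),A)$ is divisible. Let $I\subseteq\cH(A/C)$ be its image under \eqref{eq:Sel}. The snake lemma gives an exact sequence
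\[
H^1(G_S(K_\infty),A)[3]\longrightarrow I[3]\longrightarrow\Sel(E'/K_\infty)/3\longrightarrow 0.
\]
Thus $\Sel(E'/K_\infty)/3$ embeds in the cokernel of $H^1(G_S(K_\infty),A)[3]\rightarrow\cH(A/C)[3]$. Dually, $X^-[3]$ is a quotient of $R_\pp\oplus R_\ppb$, and so it is small. The module $X^-[3^\infty]$ has a finite filtration whose graded pieces embed in $X^-[3]$. It is therefore finitely generated over $\Lambda(H_1)$.

Suppose that $X(E/F_\infty)\in\MHG$. As $H_1$ is open in $H$, the module $X^-/X^-[3^\infty]$ is then finitely generated over $\Lambda(H_1)$, and hence so is $X^-$. By \eqref{eq:mod3} the module $N_\pp$ is small, and by Proposition~\ref{prop:control} the group $Y_\pp(K^\cyc)$ is finite. But \eqref{eq:corank} and Proposition~\ref{prop:cyc} give
\[
{\rm corank}_\Omega\,Y_\pp(K^\cyc)=\dim\Sel_\pp(\bF_3)+\dim\Sel_\pp(\mu_3)=1,
\]
a contradiction.
\end{proof}

\section{A reciprocity formula}\label{sec:reciprocity}

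No elliptic curve appears in this section or the next. We work with continuous inhomogeneous cochains, so that $d(\alpha\cup\beta)=d\alpha\cup\beta+(-1)^{\deg\alpha}\alpha\cup d\beta$.

\subsubsection*{The obstruction}

Let $\Sigma_3$ be the set of places of $M$ above $3$ and $\infty$. Fix a cocycle
\[
x:G_{\Sigma_3}\longrightarrow\cK(\omega\Psi)
\]
whose class spans $\Sel_\pp(\mu_3)$. After scaling, we may assume that it takes values in $\Omega$. Fix $\tau\in G_\bQ$ which is nontrivial on $M$ and trivial on $\bQ(\mu_{3^\infty})$, and put
\[
x^\tau(g)=x(\tau g\tau^{-1}),\qquad y(g)=\iota(x^\tau(g)).
\]
The class of $x^\tau$ spans $\Sel_\ppb(\mu_3)$. So $y$ is a cocycle with values in $\Omega(\omega\Psi^{-1})$, and it becomes a coboundary over $\cK$ at $\ppb$.

If $v\neq\ppb$ is a finite place, then on a decomposition group at $v$ we have $x=de_v$ for a unique $e_v\in\cK(\omega\Psi)$. This follows from the choice of $x$ when $v=\pp$, and from Proposition~\ref{prop:cyc}(b) otherwise.

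Let $b\in M^\times$, and write $b$ also for a Kummer cocycle of $b$. Choose $\Sigma$ containing the primes at which $b$ is not a unit. By Proposition~\ref{prop:cyc}(c) there is a cochain $z:G_\Sigma\rightarrow\cK(\Psi)$, unique up to a coboundary, with
\[
dz=b\cup x.
\]
Then $z+b\cup e_\pp$ is a cocycle on the decomposition group at $\pp$.

\begin{defn}
Let $\varphi(b)\in H^1(M_\pp,\cK(\Psi))$ be the class of $z+b\cup e_\pp$, and set
\[
\Phi(b):=\inv_\pp(\varphi(b)\cup y)\in\cK.
\]
\end{defn}

Here $\inv_v:H^2(M_v,\cK(\omega))\simeq\cK$ is the local invariant. If the Kummer cocycle is changed by $d\zeta$, then $z$ may be changed by $\zeta\cup x$, and $z+b\cup e_\pp$ changes by $d(\zeta\cup e_\pp)$. So $\varphi(b)$ is well defined. It does not depend on $\Sigma$, and the construction is additive in $b$. Thus $\Phi:M^\times\rightarrow\cK$ is a homomorphism.

\begin{prop}\label{prop:obstruction}
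If $\Phi(b)\neq0$, then $\Sel_\pp(U_b)=0$.
\end{prop}

\begin{proof}
Enlarging $\Sigma$ can only enlarge the Selmer group, so we may take $\Sigma$ as above. Write $(U_b)_\Psi=\cK(\Psi)\oplus\cK(\omega\Psi)$ as a vector space, in such a way that the differential on cochains is $d(u,u')=(du+b\cup u',du')$.

By \eqref{eq:leftexact}, the group $\Sel_\pp(U_b)$ injects into $\Sel_\pp(\mu_3)$. If it is nonzero, it therefore contains the class of a cocycle $(-z,x)$, and then $dz=b\cup x$. At $\pp$ this cocycle is a coboundary $(du+b\cup e,de)$. Hence $e=e_\pp$ and $z+b\cup e_\pp=-du$, so that $\varphi(b)=0$.
\end{proof}

\subsubsection*{The formula}

For $v\notin\Sigma$, a Frobenius element at $v$ means any element of the arithmetic Frobenius conjugacy class in $G_\Sigma$.

\begin{thm}\label{thm:formula}
There are a finite conjugation-stable set $\Sigma_0\supseteq\Sigma_3$, an integer $m_0\geqslant0$ and a sign $\epsilon$ with the following property. For every $b\in M^\times$ and every choice of Frobenius elements $g_v\in G_{\Sigma_0}$,
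\[
\Phi(b)\equiv\epsilon\sum_{v\notin\Sigma_0}\ord_v(b)\cdot\frac{x(g_v)\,y(g_v)}{\omega\Psi(g_v)-1}\pmod{T^{-m_0}\Omega}.
\]
\end{thm}

\begin{proof}
The cocycle $x\cup y$ takes values in $\Omega$ with trivial action. Its class lies in $H^2(G_{\Sigma_3},\bF_3)\otimes\Omega$, where the first factor is finite. At each finite place $v$, one of $x$ and $y$ is a coboundary over $\cK$. So this class vanishes in $H^2(M_v,\bF_3)\otimes\cK$, and hence in $H^2(M_v,\bF_3)\otimes\Omega$.

The group $H^2(M,\bF_3)$ embeds in the Brauer group of $K$, so its everywhere locally trivial classes are zero. The class of $x\cup y$ therefore vanishes on $G_{\Sigma_0}$ for some finite $\Sigma_0$, which we take to be stable under conjugation. Fix a continuous cochain
\[
s:G_{\Sigma_0}\longrightarrow\Omega,\qquad ds=x\cup y.
\]
Write $y=df$ on a decomposition group at $\ppb$, and define local cochains
\[
s_v=s-e_v\cup y\quad(v\neq\ppb),\qquad s_\ppb=s+x\cup f.
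\]
Each $s_v$ is a cocycle, that is, a homomorphism from the decomposition group to $\cK$. None of them depends on $b$.

Given $b$, choose $\Sigma\supseteq\Sigma_0$ and $z$ as above. Then
\[
c=z\cup y+b\cup s
\]
is a $2$-cocycle on $G_\Sigma$ with values in $\cK(\omega)$. At a finite place $v\neq\ppb$ we have
\[
c=(z+b\cup e_v)\cup y+b\cup s_v.
\]
The first term has invariant $\Phi(b)$ if $v=\pp$. If $v\nmid3$ it has invariant zero, because $H^1(M_v,\cK(\Psi))=0$. At $\ppb$ we have $c=b\cup s_\ppb-d(z\cup f)$. The real places contribute nothing, and the invariants of $c$ add up to zero. Hence
\[
\Phi(b)=-\sum_{v\in\Sigma,\ v\nmid\infty}\inv_v(b\cup s_v).
\]

For $v\in\Sigma_0$, the summand depends only on the class of $b$ in the finite group $M_v^\times/M_v^{\times3}$. These summands therefore lie in $T^{-m_0}\Omega$ for some $m_0\geqslant 0$ independent of $b$.

For $v\notin\Sigma_0$, use a decomposition group whose Frobenius is $g_v$. The homomorphism $s_v$ is unramified, so local class field theory gives $\inv_v(b\cup s_v)=\epsilon\ord_v(b)s_v(g_v)$ for a universal sign $\epsilon$. Finally, $x(g_v)=(\omega\Psi(g_v)-1)e_v$, and so
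\[
s_v(g_v)=s(g_v)-\frac{x(g_v)\,y(g_v)}{\omega\Psi(g_v)-1}.
\]
Since $s(g_v)\in\Omega$, the formula follows.
\end{proof}

\section{Level sets of the obstruction}\label{sec:level}

Define a homomorphism $\phi:M^\times\rightarrow\cK$ by $\phi(a)=\Phi(a/\overline a)$. We first show that it has poles of arbitrarily large order on sets of primes of positive density.

\begin{prop}\label{prop:poles}
There is an integer $m_1$ with the following property. For every large $n$ there is a set $\cP_n$ of principal prime ideals of $M$, of positive natural density, such that
\[
\ord_T\phi(\pi)=m_1-3^n
\]
for every generator $\pi$ of every prime in $\cP_n$.
\end{prop}

\begin{proof}
Consider the continuous function $\Theta:G_{\Sigma_0}\rightarrow\Omega$ given by
\[
\Theta(g)=x(g)y(g)-x(\tau g\tau^{-1})y(\tau g\tau^{-1}).
\]
On $\mathcal{N}=G_{\Sigma_0}(K^\cyc)$ the cocycle $x$ is a homomorphism, and $\tau^2$ lies in $\mathcal{N}$. So
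\begin{equation}\label{eq:Theta}
\Theta(g)=x(g)\,\iota(x^\tau(g))-x^\tau(g)\,\iota(x(g))\qquad(g\in\mathcal{N}).
\end{equation}

The image of $(x,x^\tau):\mathcal{N}\rightarrow\Omega^2$ is a closed subgroup. It is stable under $\Gamma$, by conjugation in $G_{\Sigma_0}(K)$, so it is an $\Omega$-submodule. The classes of $x$ and $x^\tau$ are linearly independent by Proposition~\ref{prop:cyc}(d). They remain so on $\mathcal{N}$, because $H^1(\Gal(K^\cyc/M),\cK(\omega\Psi))=0$. Hence the image has rank $2$, and it is open. The image of the subgroup of $\mathcal{N}$ fixing the Hilbert class field of $M$ is then open too.

For large $m$ we can therefore find $g_0\in\mathcal{N}$, trivial on the Hilbert class field, with $x(g_0)=(1+T)T^m$ and $x^\tau(g_0)=T^m$. By \eqref{eq:Theta},
\[
\Theta(g_0)=T^m\iota(T)^m\bigl((1+T)-(1+T)^{-1}\bigr)\neq0.
\]
Put $m_1=\ord_T\Theta(g_0)$. Choose an open normal subgroup $\mathcal{U}$ of $G_{\Sigma_0}$, fixing $K$ and the Hilbert class field, such that $\ord_T\Theta=m_1$ on $g_0\mathcal{U}$. Since $\Psi(g_0)=1$ and $\Psi(\mathcal{U})$ is open in $\Gamma$, the open and closed set
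\[
\mathcal{U}_n=\{g\in g_0\mathcal{U}:\ \textrm{$\Psi(g)$ generates $\Gamma^{3^n}$}\}
\]
is nonempty for all large $n$.

Let $\cP_n$ be the set of primes $\fl\notin\Sigma_0$ which are split over $\bQ$ and have a Frobenius element $g\in\mathcal{U}_n$. These primes are principal, and by Chebotarev's theorem they have positive natural density. If $\fl=(\pi)$, then $\tau g\tau^{-1}$ is a Frobenius element at $\overline\fl$. Theorem~\ref{thm:formula} gives
\[
\phi(\pi)\equiv\epsilon\,\frac{\Theta(g)}{\Psi(g)-1}\pmod{T^{-m_0}\Omega}.
\]
As $\ord_T(\Psi(g)-1)=3^n$, the result holds once $3^n>m_0+m_1$.
\end{proof}

For $a\in M$ put $\Vert a\Vert=\max(\vert a\vert,\vert\overline a\vert)$, and let $\cB(Y)$ be the set of nonzero $a\in\cO_M$ with $\Vert a\Vert\leqslant Y$.

\begin{thm}\label{thm:density}
For every $c\in\cK$, the set $\cB_c(Y)=\{a\in\cB(Y):\phi(a)=c\}$ has $o(Y^2)$ elements as $Y\rightarrow\infty$.
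\end{thm}

\begin{proof}
There are constants $C_1,C_2$, depending only on $M$, with the following two properties. First, $\#\cB(Y)\leqslant C_1Y^2$ for all $Y>0$. Second, each principal prime $\fl$ has a generator $\pi_\fl$ with $\min(\vert\pi_\fl\vert,\vert\overline\pi_\fl\vert)\geqslant\sqrt{{\rm N}\fl}/C_2$.

Fix an integer $R\geqslant1$, and take $R$ of the sets $\cP_n$ from Proposition~\ref{prop:poles}. They are disjoint and have positive density. So there are $\eta>0$ and $i_0$ such that, for $i\geqslant i_0$, each of them contains at least $k_i=\lceil\eta2^i/i\rceil$ primes with norm in $(2^i,2^{i+1}]$.

Fix $i_1\geqslant i_0$. For each $i$ with $i_0\leqslant i\leqslant i_1$, form $k_i$ disjoint $R$-tuples of primes with norms in this interval, each tuple having one member in each of the $R$ sets. Let $\cP$ be the set of all the primes used, and put
\[
\sigma=\sum_{\fl\in\cP}\frac1{{\rm N}\fl}\geqslant\frac R2\sum_{i=i_0}^{i_1}k_i2^{-i},\qquad\nu(a)=\#\{\fl\in\cP:\fl\mid a\}.
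\]
Note that $\sigma\rightarrow\infty$ as $i_1\rightarrow\infty$.

Consider one tuple with norms in $(2^i,2^{i+1}]$. As $\fl$ runs over it, the values $\phi(\pi_\fl)$ are distinct. Hence the $R$ sets
\[
\{a/\pi_\fl:\ a\in\cB_c(Y),\ \fl\mid a\}\subseteq\cB(C_2Y2^{-i/2})
\]
lie in distinct level sets of $\phi$, and so they are disjoint. Summing over all tuples, we obtain
\begin{equation}\label{eq:upper}
\sum_{a\in\cB_c(Y)}\nu(a)\leqslant C_1C_2^2Y^2\sum_{i=i_0}^{i_1}k_i2^{-i}\leqslant\frac{2C_1C_2^2}{R}\,\sigma Y^2.
\end{equation}

As $Y\rightarrow\infty$, the set $\cB(Y)$ becomes equidistributed modulo $\prod_{\fl\in\cP}\fl$. So the mean of $(\nu-\sigma)^2$ on $\cB(Y)$ is at most $\sigma+o(1)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:variance}
\sum_{a\in\cB(Y)}\vert\nu(a)-\sigma\vert\leqslant(\sqrt\sigma+o(1))\,C_1Y^2.
\end{equation}
Since $\sigma\leqslant\nu(a)+\vert\nu(a)-\sigma\vert$, inequalities \eqref{eq:upper} and \eqref{eq:variance} give
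\[
\limsup_{Y\rightarrow\infty}\frac{\#\cB_c(Y)}{Y^2}\leqslant\frac{2C_1C_2^2}{R}+\frac{C_1}{\sqrt\sigma}.
\]
Let $i_1\rightarrow\infty$, and then $R\rightarrow\infty$.
\end{proof}

\section{Proof of Theorem~A}\label{sec:proof}

It remains to parametrize $\cE_M$ and to find a suitable Kummer class in the division tower. The Hesse cubic $X^3+Y^3+Z^3=3uXYZ$ has $j$-invariant $27u^3(u^3+8)^3/(u^3-1)^3$. Put $\gamma=u-1$ and $t=\gamma+3+3/\gamma$. Then
\[
u^3-1=\gamma^2t,\qquad u(u+2)=\gamma(t+1),\qquad u^2-2u+4=\gamma(t-3),
\]
so this $j$-invariant equals
\[
J(\gamma):=\frac{27(t+1)^3(t-3)^3}{t^3}.
\]
It is a rational function of $\gamma$ of degree $12$.

\begin{lem}\label{lem:hesse}
\hfill
\begin{enumerate}
\item[(a)] If $E\in\cE_M$, then $j(E)=J(\gamma)$ for some $\gamma\in M$ such that $\gamma\overline\gamma=3$ and $\gamma/\overline\gamma$ is a cube in $F_\infty$.
\item[(b)] If $\gamma\in M$ satisfies $\gamma\overline\gamma=3$ and $\ord_\pp(\gamma)=-1$, then $J(\gamma)\in\cJ_M$.
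\end{enumerate}
\end{lem}

\begin{proof}
Consider the coarse moduli curve over $\bQ$ of triples $(E,W_1,W_2)$, where $W_1,W_2$ are distinct subgroups of order $3$. It has degree $12$ over the $j$-line. The Hesse cubic has $3$-torsion $\bZ/3\bZ\oplus\mu_3$, so it defines a map from the $u$-line to this curve. Comparing degrees shows that the map is an isomorphism.

The geometric automorphism group of the $u$-line over the $j$-line is $A_4$, acting faithfully on the four cusps $u=\infty,1,\zeta_3,\zeta_3^2$. An automorphism defined over $\bQ$ commutes with the transposition of the last two cusps. So at most one nontrivial automorphism is defined over $\bQ$. The exchange of $W_1$ and $W_2$ is such an automorphism, and so is $\gamma\mapsto3/\gamma$. Hence they coincide.

For (a), the triple $(E,W_1,W_2)$ gives a point $\gamma\in M$ with $j(E)=J(\gamma)$ and $\overline\gamma=3/\gamma$. Then $t\in\bQ$. Also $j(E)\neq0,1728$, because $\ord_3(j(E))\leqslant0$. The curve
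\[
E_1:\ Y^2+3uXY+Y=X^3
\]
has discriminant $27(u^3-1)$, and its quotient by $\langle(0,0)\rangle$ has $j$-invariant $J(\gamma)$. So over $M$, the curve $E$ is $3$-isogenous to a quadratic twist of $E_1$. The $3$-division field of this twist lies in $F_\infty$ and contains a cube root of its discriminant. Twisting multiplies the discriminant by a sixth power, so $u^3-1=\gamma^2t$ is a cube in $F_\infty$. Its conjugate $\overline\gamma^2t$ is a cube too, since $F_\infty/\bQ$ is Galois. Hence $(\gamma/\overline\gamma)^2$ is a cube, and so is $\gamma/\overline\gamma$.

For (b), we have $t\in\bQ$ and $\ord_3(t)=-1$. So $j=J(\gamma)$ is rational, and $j$ and $j-1728$ are $3$-adic units. The curve
\[
E:\ Y^2+XY=X^3-\frac{36}{j-1728}X-\frac1{j-1728}
\]
has invariant $j$ and discriminant $j^2/(j-1728)^3$. It has good reduction at $3$, and the reduction is ordinary because $j\not\equiv0\pmod 3$. Since ${\rm Aut}(E_{\overline\bQ})=\{\pm1\}$, the points of the $u$-line above $j$ correspond Galois-equivariantly to the ordered pairs of distinct lines in $E[3]$. The pair attached to $\gamma$ is fixed by $G_M$ and reversed by the other elements of $G_\bQ$. So $E[3]$ is induced from $G_M$, and $E\in\cE_M$.
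\end{proof}

\begin{proof}[Proof of Theorem~A]
Choose $\gamma_0\in M$ of norm $3$. After multiplying it by a suitable $a/\overline a$, we may assume that $\ord_\pp(\gamma_0)=-1$. Call $a\in\cO_M$ primitive if no rational prime divides it. By Hilbert's Theorem~90, the elements of norm $3$ are the
\[
\gamma_a=\gamma_0\,a/\overline a
\]
with $a$ primitive, and $\gamma_a$ determines $a$ up to sign.

For primitive $a$, the ideal $(a,\overline a)$ divides the different of $M$. So the absolute multiplicative height of $\gamma_a$ is $\asymp\Vert a\Vert$. As $J$ has degree $12$, the height of $J(\gamma_a)$ is $\asymp\Vert a\Vert^{12}$, and the map $a\mapsto J(\gamma_a)$ is at most $24$-to-one.

A positive proportion of the elements of $\cB(Y)$ are primitive and prime to $3$. For these $\ord_\pp(\gamma_a)=-1$, and so $J(\gamma_a)\in\cJ_M$ by Lemma~\ref{lem:hesse}(b). This proves that $\#\cJ_M(B)\gg B^{1/6}$.

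Now set
\[
\cZ_M=\{J(\gamma):\ \gamma\in M,\ \gamma\overline\gamma=3,\ \Phi(\gamma/\overline\gamma)=0\},
\]
and put $c=\Phi(\gamma_0/\overline\gamma_0)$. Since $\cK$ has characteristic $3$,
\[
\Phi(\gamma_a/\overline\gamma_a)=c+2\phi(a)=c-\phi(a).
\]
Each element of $\cZ_M(B)$ is therefore of the form $J(\gamma_a)$ with $a\in\cB_c(C_3B^{1/12})$, for a constant $C_3$ independent of $B$. By Theorem~\ref{thm:density}, we get $\#\cZ_M(B)=o(B^{1/6})$.

Finally, let $E\in\cE_M$ with $j(E)\notin\cZ_M$. Take $\gamma$ as in Lemma~\ref{lem:hesse}(a), and put $b=\gamma/\overline\gamma$. Then $b$ is a cube in $F_\infty$ and $\Phi(b)\neq0$, so $\Sel_\pp(U_b)=0$ by Proposition~\ref{prop:obstruction}. By Theorem~\ref{thm:criterion}, the module $X^-/3X^-$ is $\bF_3[[G_1]]$-torsion and $X(E/F_\infty)\notin\MHG$.
\end{proof}

\end{document}
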